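\documentclass{article}

\usepackage{amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Real}{Re}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\As}{\mathfrak{A}}
\newcommand{\KK}{K\!K}
\newcommand{\av}{\frac{1}{|S|}\sum_{s\in S}}
\newcommand{\Lcb}{\Lambda_{\mathrm{cb}}}

\begin{document}

\title{Quantisation, $\KK$-theory and property (T)}
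\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a countable group with property (T), and $A$ a separable unital $C^*$-algebra with a trace. We construct quantum reduction maps on $\KK(C^*(\Gamma), A)$ and on $E(C^*(\Gamma),A)$. They show that two representations of $\Gamma$ in $A$ with the same class are conjugate in the von Neumann algebra of the trace. They also show that if a group has an infinite subgroup with property (T), then neither its reduced nor its full $C^*$-algebra is $\KK$-equivalent to a nuclear algebra, so both fail the universal coefficient theorem. This extends a theorem of Skandalis from hyperbolic Kazhdan groups to all infinite Kazhdan groups, and determines the semisimple Lie groups for which Dirac induction with coefficients is a $\KK$-equivalence. In addition, a Kazhdan group without nontrivial finite normal subgroups is determined, up to countably many possibilities, by the $\KK$-class of its reduced $C^*$-algebra.
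\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Quantisation and Dirac induction}

Let $G$ be a connected semisimple Lie group with finite centre, and $K<G$ a maximal compact subgroup. Landsman \cite{Landsman} defined the quantisation of a proper cocompact Hamiltonian action as a class in the $K$-theory of a group $C^*$-algebra, by means of the assembly map of \cite{BCH}. Hochs \cite{Hochs} showed that $K_*(C^*_r(G))$ is generated by quantisations of presymplectic manifolds, and proved that quantisation commutes with reduction for manifolds induced from $K$. (See \cite{HM} for $\mathrm{Spin}^c$-manifolds, and \cite{HL} for discrete groups.) The reduction maps in \cite{Hochs} exist because \emph{Dirac induction} identifies $K_*(C^*_r(G))$ with the representation ring of $K$ \cite{CEN}.

Landsman's proposal was bivariant: quantisation should be a functor to Kasparov's category $\KK$, and reduction should be composition there. Dirac induction is bivariant as well. For every separable $G$-$C^*$-algebra $A$, the Dirac element of \cite{Kasparov} descends to a class
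\begin{equation} \label{eq Dirac}
D_A \in \KK\bigl( (A\otimes C_0(T^*(G/K)))\rtimes G,\ A\rtimes_r G\bigr).
\end{equation}
For $A=\C$ it gives Dirac induction. For $A=C_0(G/\Gamma)$, with $\Gamma<G$ discrete, it gives the assembly map of $\Gamma$. The picture in \cite{Hochs}, where every quantum object comes from a proper action, holds in the category $\KK$ precisely if $D_A$ is invertible. This leads to two questions. When is $D_A$ invertible? If it is not, what does the $\KK$-class of $C^*_r(\Gamma)$ contain that proper actions do not see?

\subsection{Property (T)}

If $G$ has the Haagerup property, then $D_A$ is always invertible \cite{HK}. In the other direction, Skandalis \cite{Skandalis} proved that for lattices $\Gamma$ in $\mathrm{Sp}(n,1)$, $n \geq 2$, the algebra $C^*_r(\Gamma)$ is not $\KK$-equivalent to any nuclear algebra. His proof applies to all infinite hyperbolic groups with property (T). He lets $\Gamma\times\Gamma$ act on $\ell^2(\Gamma)$ from both sides, and observes that the Kazhdan projection of the diagonal acts as a nonzero compact operator. He then uses the Akemann--Ostrand property: this representation is tempered modulo compact operators. That property is a feature of negative curvature. It fails as soon as an infinite subgroup commutes with a nonamenable one, for example in $\mathrm{SL}_4(\Z)$. We know of no earlier version of Skandalis's theorem for lattices in simple groups of higher rank.

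We keep Skandalis's use of the Kazhdan projection, and replace the Akemann--Ostrand property by an estimate that holds for every Kazhdan group (Lemma \ref{lem finite}). For groups whose nontrivial conjugacy classes are infinite, it says the following. Let $\rho$ be the right regular representation, and $S$ a generating set. Then for \emph{arbitrary} contractions $a_s$ in $M_n(C^*_r(\Gamma))$, the real part of the average of the operators $a_s\rho(s)$ has only finite spectrum, of total multiplicity at most $4n$, in a fixed neighbourhood of $1$. The multiplicity of $1$ therefore defines an index, even for asymptotic morphisms. This index is a quantum reduction map at the trivial representation, and it makes sense for the reduced $C^*$-algebra.

The rigidity of bimodules over Kazhdan groups is due to Connes and to Connes and Jones \cite{Connes80, CJ}. Lemma \ref{lem finite} is related to Connes's theorem \cite{Connes76} that a full $\mathrm{II}_1$ factor and its commutant generate a $C^*$-algebra containing the compact operators. Our countability results adapt separability arguments of Connes, Ozawa and Popa \cite{Connes80, Ozawa04, Popa}. The new point is that this rigidity survives the passage to $\KK$-theory and $E$-theory.

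\subsection*{Notation}

Throughout, $\Gamma$ is a countable discrete group with property (T), and $S$ is a finite symmetric generating set containing the identity. Put $m := \av s \in C^*(\Gamma)$. By property (T), there is a $\kappa\in(0,1)$ such that
\begin{equation} \label{eq gap}
\spec(m) \subset [-1+\kappa, 1-\kappa]\cup\{1\}.
\end{equation}
The spectral projection $p$ of $m$ at $1$ acts in every unitary representation as the projection onto the invariant vectors. See \cite{BHV} for property (T), and \cite{BO} for completely positive maps and approximation properties. We write $\K=\K(\ell^2)$, $\Sigma A = C_0(\R)\otimes A$, and $L\Gamma$ for the group von Neumann algebra. Tensor products of $C^*$-algebras are minimal, and `ccp' means contractive and completely positive.

\section{Results}

We first state a rigidity theorem for bivariant $K$-theory. We then apply it to group $C^*$-algebras and Dirac induction, and to quantisations of coadjoint orbits.

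\subsection{The main result} \label{sec main}

Let $A$ be a separable unital $C^*$-algebra with a tracial state $\tau$, and let $M$ be the von Neumann algebra generated by $A$ in the GNS representation of $\tau$. A homomorphism $u\colon \Gamma\to U(A)$ defines a class in $\KK(C^*(\Gamma),A)$. Let $[u]\in E(C^*(\Gamma),A)$ be the image of this class in $E$-theory \cite{CH}. We call $u$ \emph{weakly mixing} if the representation of $\Gamma$ on $L^2(M)$ by left multiplication has no nonzero finite-dimensional subrepresentation.

\begin{theorem}[Rigidity in bivariant $K$-theory] \label{thm main}
Let $u,v\colon\Gamma\to U(A)$ be homomorphisms.
\begin{enumerate}
\item[(a)] One has
\[
\boxed{[u]=[v] \quad\Longrightarrow\quad \text{$u$ and $v$ are unitarily conjugate in $M$.}}
\]
\item[(b)] If $u$ is weakly mixing, then no nonzero multiple of $[u]$ factors in $E$-theory through a separable nuclear $C^*$-algebra. So $A$ is neither $E$-equivalent nor $\KK$-equivalent to a nuclear algebra. Moreover, $A$ is not $K$-nuclear in the sense of \cite{Skandalis}.
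\end{enumerate}
\end{theorem}

In particular, the character $g\mapsto \tau(u_g)$ depends only on the $\KK$-class of $u$.

\subsection{Special cases} \label{sec special}

A separable $C^*$-algebra satisfies the universal coefficient theorem if and only if it is $\KK$-equivalent to a commutative one (Theorem 23.10.5 in \cite{Blackadar}).

\begin{corollary}[Failure of the universal coefficient theorem] \label{cor UCT}
Let $\Gamma'$ be a countable group containing an infinite subgroup with property (T). Then $C^*_r(\Gamma')$ and $C^*(\Gamma')$ are not $K$-nuclear, are not $\KK$- or $E$-equivalent to nuclear algebras, and do not satisfy the universal coefficient theorem.
\end{corollary}

This includes $\mathrm{SL}_n(\Z)$ for $n\geq 3$, and all lattices in simple real or $p$-adic groups of rank at least two. It answers the first question in the introduction.

\begin{corollary}[Dirac induction in $\KK$-theory] \label{cor Dirac}
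Let $G$ be a connected semisimple Lie group with finite centre. The class \eqref{eq Dirac} is invertible for all $A$ if and only if every noncompact simple factor of $G$ is locally isomorphic to some $\mathrm{SO}(n,1)$ or $\mathrm{SU}(n,1)$. For all other $G$, there is a discrete subgroup $\Gamma$ such that $D_{C_0(G/\Gamma)}$ is not invertible even in $E$-theory.
\end{corollary}

For groups containing $\mathrm{Sp}(2,1)$, noninvertibility in $\KK$-theory already follows from \cite{Skandalis}. That argument does not reach groups such as $\mathrm{SL}_3(\R)$ or $\mathrm{Sp}_4(\R)$.

We turn to the second question. We say that $A$ is \emph{built from} a separable $C^*$-algebra $B$ if it lies in the localising subcategory of $\KK$ generated by $B$ \cite{MN}. This is the smallest class containing $B$ that is closed under $\KK$-equivalence, suspension, countable direct sums, and cones of $\KK$-morphisms. In particular, any algebra $\KK$-equivalent to $B$ is built from $B$. We write $\Lcb$ for the Cowling--Haagerup constant of a group or a $C^*$-algebra \cite{CoHa}. A group is weakly amenable if this constant is finite.

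\begin{theorem}[Invariants of the $\KK$-class] \label{thm invariants}
Let $B$ be a separable $C^*$-algebra.
\begin{enumerate}
\item[(a)] If $C^*_r(\Gamma)$ is built from $B$, then
\[
\boxed{\Lcb(\Gamma)\leq \Lcb(B).}
\]
\item[(b)] Suppose $\Gamma$ has no nontrivial amenable normal subgroups, and $C^*_r(\Gamma)$ is built from $C^*_r(\Gamma')$ for a countable weakly amenable group $\Gamma'$. Then $L\Gamma$ embeds in a corner of finite trace of $\B(\ell^2)\bar\otimes L\Gamma'$.
\item[(c)] Up to isomorphism, there are only countably many Kazhdan groups $\Gamma$ without nontrivial finite normal subgroups for which $C^*_r(\Gamma)$ is built from $B$.
\end{enumerate}
\end{theorem}

Hyperbolic groups are weakly amenable \cite{Ozawa08}, and lattices in simple Lie groups of higher rank are not \cite{Haagerup16}. By (a), the reduced algebra of such a lattice is not built from that of any hyperbolic group. By (b), if two torsion-free hyperbolic Kazhdan groups have $\KK$-equivalent reduced algebras, then each of their factors embeds in an amplification of the other. Part (c) is a $\KK$-theoretic analogue of Popa's theorem \cite{Popa} that Connes's rigidity conjecture holds up to countable classes.

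\subsection{Orbit methods} \label{sec orbit}

Let $K$ be a nontrivial compact connected Lie group with trivial centre, and suppose that $\Gamma$ is a dense subgroup of $K$. Such subgroups exist for $K=\mathrm{SO}(5)$, for example \cite{Margulis}. A representation $V$ of $K$ gives a homomorphism $g\mapsto V(g)\otimes g$ from $C^*_r(\Gamma)$ to $\End(V)\otimes C^*_r(\Gamma)$. This defines the descent map
\[
j\colon R(K)\to \KK(C^*_r(\Gamma),C^*_r(\Gamma)).
\]
For a compact prequantised Hamiltonian $K$-manifold $N$, let $Q_K(N)\in R(K)$ be its equivariant Riemann--Roch number. Let $Q(N_\lambda)$ be the Riemann--Roch number of its reduction at a dominant weight $\lambda$, in the sense of \cite{MS}. The irreducible representation $V_\lambda$ of $K$ is not tempered as a representation of $\Gamma$, but one can still reduce at it.

\begin{proposition}[Quantisation commutes with reduction at nontempered representations] \label{prop QR}
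There are homomorphisms $R^\lambda\colon \KK(C^*_r(\Gamma),C^*_r(\Gamma))\to\Z$, vanishing on all classes that factor through separable nuclear algebras, such that
\[
\boxed{R^\lambda\bigl(j(Q_K(N))\bigr) = Q(N_\lambda).}
\]
In particular, the quantisations of the integral coadjoint orbits of $K$ are linearly independent in $\KK(C^*_r(\Gamma),C^*_r(\Gamma))$, even modulo such classes.
\end{proposition}

Next, let $G$ be a connected simple Lie group of Hermitian type, with trivial centre and real rank at least two. Let $\Gamma_0<G$ be a cocompact lattice, and $\Gamma$ its preimage in the universal cover $\widetilde G$. Then $\Gamma$ has property (T) \cite{BHV}, and contains the infinite centre $Z$ of $\widetilde G$. For a character $\chi$ of $Z$, let $A_\chi$ be the $C^*$-algebra generated by the representation of $\Gamma$ induced from $\chi$. It is a twisted reduced $C^*$-algebra of $\Gamma_0$.

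These algebras arise when one quantises the coadjoint orbit $G/K$, with its symplectic form divided by $\hbar$. Then $Z$ acts on the prequantum line bundle by a character $\chi$ depending on $\hbar$, and the $\Gamma_0$-equivariant quantisation lies in $K_0(A_\chi)$.

\begin{proposition}[Dependence on Planck's constant] \label{prop Planck}
For each separable $C^*$-algebra $B$, there are only countably many $\chi$ such that $A_\chi$ is built from $B$. So the algebras $A_\chi$ form uncountably many $\KK$-equivalence classes, and no countable set of objects generates $\KK$ as a localising subcategory.
\end{proposition}

\subsection*{Generalisations}

Our results concern bivariant $K$-theory. They do not decide the Baum--Connes conjecture with coefficients for groups of higher rank, which asks only that \eqref{eq Dirac} be bijective on $K$-theory groups. Indeed, that conjecture holds for hyperbolic Kazhdan groups \cite{Lafforgue}. For counterexamples at the level of $K$-theory, which involve specially constructed groups, see \cite{HLS, OpenAI}. We also do not know if weak amenability is needed in Theorem \ref{thm invariants}(b).

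\section{Reduction in $E$-theory} \label{sec red}

In this section, $M$ is any von Neumann algebra with a faithful normal tracial state $\tau$, and $w\colon\Gamma\to U(M)$ is a homomorphism. We construct the quantum reduction map at $w$.

\subsection{Finite multiplicities}

Let $P := w(\Gamma)'\cap M$, and let $E_P\colon M\to P$ be the trace-preserving conditional expectation. On $L^2(M)$, it is the projection onto the vectors invariant under conjugation by $w(\Gamma)$. Consider the Hilbert space and the representation
\[
H := \ell^2\otimes L^2(M), \qquad \rho(g)\xi := \xi w_g^{-1}.
\]
Let $\NN\subset\B(H)$ be the commutant of the right action of $P$. It contains $\rho(\Gamma)$ and the left action of $\K\otimes M$, and these two commute.

Every right Hilbert $P$-module has the form $\bigoplus_k q_kL^2(P)$ for projections $q_k\in P$, and its dimension is $\sum_k\tau(q_k)$. This dimension $\dim_P$ defines a semifinite trace on $\NN$. Let $\J\subset\NN$ be the closed ideal generated by the projections of finite dimension. The group $K_0(\J)$ is generated by classes $[F]$ of closed $P$-submodules $F\subset H$ of finite dimension. Each central projection $z\in P$ defines a homomorphism
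\[
\dim_z\colon K_0(\J)\to\R, \qquad \dim_z[F] = \dim_P(Fz).
\]

In the following lemma, the elements $a_s$ need not satisfy any relations.

\begin{lemma} \label{lem finite}
Let $a_s\in M_n(M)$, for $s\in S$, be contractions, and let
\[
X := \Real\Bigl(\av a_s\rho(s)\Bigr)\in\NN.
\]
Then the spectral subspace of $X$ for $(1-\kappa/4,\infty)$ has $P$-dimension at most $4n$. Consequently, for all contractions $a_s\in\K\otimes M$, the image of $X$ in $\NN/\J$ is at most $1-\kappa/4$.
\end{lemma}
\begin{proof}
The spectral subspace is a $P$-submodule of $\C^n\otimes L^2(M)$. Write it as $\bigoplus_k q_kL^2(P)$, and let $\xi_k$ be the vector corresponding to $q_k$. Then $E_P(\xi_k^*\xi_l)=\delta_{kl}q_k$. Choose finitely many indices $1,\dots,N$, and put $d:=\sum_{k=1}^N\tau(q_k)$. It is enough to show that $d\leq 4n$.

Extend $\tau$ to matrices by summing over the diagonal, and extend $E_P$ entrywise. Let $V$ be the $n\times N$ matrix over $L^2(M)$ with columns $\xi_k$, and let $V=Uh$ be its polar decomposition. Then $h\in L^2(M_N(M))$ is positive, and
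\[
\|h\|_2^2=d,\qquad E_P(h^2)\leq 1,\qquad \tau(U^*U)=\tau(UU^*)\leq n.
\]
We have $E_P(h)^2\leq E_P(h^2)\leq 1$, so $0\leq E_P(h)\leq 1$. Hence
\begin{equation} \label{eq upper}
\|E_P(h)\|_2^2\leq\tau(E_P(h))=\tau(h\,U^*U)\leq\sqrt{dn}.
\end{equation}

Let $c_s:=U^*a_sU$, and let $w_s$ act diagonally on $M_N(M)$. By the Cauchy--Schwarz inequality,
\[
\begin{split}
\Bigl|\sum_{k=1}^N\langle a_s\rho(s)\xi_k,\xi_k\rangle\Bigr|
&=\bigl|\tau(hc_shw_s^*)\bigr|\\
&\leq\|h^{1/2}c_sh^{1/2}\|_2\,\|h^{1/2}w_s^*h^{1/2}\|_2
\leq\sqrt d\,\tau(hw_shw_s^*)^{1/2}.
\end{split}
\]
On the other hand, $\sum_k\langle X\xi_k,\xi_k\rangle\geq(1-\kappa/4)d$. Average over $s$ and square. Applying \eqref{eq gap} to the conjugation representation on $L^2(M_N(M))$, we obtain
\[
(1-\kappa/2)d\leq\av\tau(hw_shw_s^*)\leq(1-\kappa)d+\kappa\|E_P(h)\|_2^2.
\]
With \eqref{eq upper}, this gives $d/2\leq\sqrt{dn}$, so $d\leq 4n$.

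The last claim follows because contractions in $\K\otimes M$ are norm limits of contractions in the algebras $M_n(M)$.
\end{proof}

\subsection{The reduction map}

For a $C^*$-algebra $D$, write
\[
\widehat D:=\Sigma D\otimes\K,\qquad \As D:=C_b([1,\infty),D)/C_0([1,\infty),D).
\]
The functor $\As$ is exact. For separable $A$ and $B$, the group $E(A,B)$ consists of the homotopy classes of asymptotic morphisms, i.e.\ of $*$-homomorphisms $\widehat A\to\As\widehat B$. Homotopies are $*$-homomorphisms to $\As C([0,1],\widehat B)$. See \cite{CH}, or Section 25 of \cite{Blackadar}. We embed $\Sigma A$ in $\widehat A$ by a fixed projection of rank one. We also fix functions $f_k\in C_0(\R)$, with values in $[0,1]$, such that $f_k=1$ on $[-k,k]$.

Let $A$ be a separable $C^*$-algebra, with a $*$-homomorphism $\iota\colon A\to M$ that need not be unital. Through $\iota$, the algebra $\widehat A$ maps to $C_0(\R,\K\otimes M)\subset C_0(\R,\NN)$. We omit $\iota$ from the notation.

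Let $\theta$ be an asymptotic morphism representing a class in $E(C^*(\Gamma),A)$. Its values commute with $\rho(\Gamma)$. By the universal property of $\Sigma C^*(\Gamma)$, there is a $*$-homomorphism
\begin{equation} \label{eq Theta}
\Theta\colon\Sigma C^*(\Gamma)\to\As C_0(\R,\NN),\qquad\Theta(f\otimes g)=\theta(f\otimes g)\rho(g).
\end{equation}
Define the $*$-homomorphism $\Theta_p$ on $C_0(\R)$ by $\Theta_p(f):=\Theta(f\otimes p)$.

\begin{lemma} \label{lem spec}
Let $\Psi$ be any $*$-homomorphism defined on $\Sigma C^*(\Gamma)$ that is nonzero on $C_0(\R)\otimes p$. Then $1\in\spec\Psi(f_k\otimes m)$ for large $k$.
\end{lemma}
\begin{proof}
The image of $C_0(\R)\otimes p$ is $C_0(F)$ for a nonempty closed set $F\subset\R$. So $1\in\spec\Psi(f_k\otimes p)$ once $[-k,k]$ meets $F$. And $f_k\otimes m$ is the sum of the self-adjoint elements $f_k\otimes p$ and $f_k\otimes m(1-p)$, whose product is zero.
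\end{proof}

\begin{lemma} \label{lem compact}
The map $\Theta_p$ takes values in $\As C_0(\R,\J)$.
\end{lemma}
\begin{proof}
Let $\overline\Theta$ be the composition of $\Theta$ with the quotient map to $\As C_0(\R,\NN/\J)$. Fix $k$, and lift each $\theta(f_k\otimes s)$ to a function $a_s(t,x)$ on $[1,\infty)\times\R$ whose values are contractions in $\K\otimes M$. The self-adjoint element $\Theta(f_k\otimes m)$ is represented by
\[
\Real\Bigl(\av a_s(t,x)\rho(s)\Bigr).
\]
So $\overline\Theta(f_k\otimes m)\leq 1-\kappa/4$ by Lemma \ref{lem finite}. By Lemma \ref{lem spec}, the map $\overline\Theta$ vanishes on $C_0(\R)\otimes p$. The claim follows from exactness of $\As$.
\end{proof}

Thus $\Theta_p$ is an asymptotic morphism from $\Sigma\C$ to $\Sigma\J$. It induces a map
\[
\Z=K_1(\Sigma\C)\to K_1(\Sigma\J)=K_0(\J).
\]

\begin{definition}
The \emph{reduction} $R_w[\theta]\in K_0(\J)$ of $[\theta]$ at $w$ is the image of $1$ under this map.
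\end{definition}

\begin{proposition} \label{prop red}
Reduction is a well-defined homomorphism
\[
R_w\colon E(C^*(\Gamma),A)\to K_0(\J).
\]
For a $*$-homomorphism $v\colon C^*(\Gamma)\to M_n(A)$, one has
\begin{equation} \label{eq mult}
R_w[v]=\bigl[\{\xi\in H;\ v_g\xi=\xi w_g\text{ for all }g\in\Gamma\}\bigr].
\end{equation}
If $R_w[\theta]\neq0$, then $1\in\spec\Theta(f_k\otimes m)$ for large $k$.
\end{proposition}
\begin{proof}
The proof of Lemma \ref{lem compact} is unchanged if $\R$ is replaced by $[0,1]\times\R$ in the target. So a homotopy of $\theta$ gives a homotopy of $\Theta_p$ as an asymptotic morphism to $\Sigma\J$. The construction respects orthogonal sums, so $R_w$ is additive.

If $\theta$ is the suspension of $v$, then $\Theta_p(f)=f\otimes e$, where $e$ is the image of $p$ in the representation $g\mapsto v_g\rho(g)$. This is the projection onto the space in \eqref{eq mult}. The last claim follows from Lemma \ref{lem spec}.
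\end{proof}

\subsection{Nuclear classes} \label{sec nuclear}

We use three known facts about asymptotic morphisms.
\begin{enumerate}
\item[(E1)] Every asymptotic morphism is given by an equicontinuous family of maps. Let such families $\varphi_t$ and $\psi_t$ represent $x\in E(A,B)$ and $y\in E(B,C)$, and fix a countable subset of $\widehat A$. Then for every sufficiently rapidly increasing continuous function $r$, the product $y\circ x$ has a representative given on that subset by $\psi_{r(t)}\circ\varphi_t$ \cite{CH}.
\item[(E2)] Classes coming from $\KK$-theory are represented by families of ccp maps \cite{HLT}.
\item[(E3)] For a Kasparov $(A,B)$-bimodule with left action $\pi$ on $\mathcal E$, the construction in \cite{CH} gives a representative of its class, up to sign, with the following property. For $f\in C_0(\R)$ with $0\leq f\leq1$, it maps $f\otimes a$ to $c_t^*(1\otimes\pi(a))c_t$, where the $c_t$ are compact contractions on $C_0(\R)\otimes\mathcal E$ that depend on $f$ but not on $a$.
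\end{enumerate}
An algebra $A$ is \emph{$K$-nuclear} if $1_A$ is represented by a Kasparov bimodule for which the maps $a\mapsto(\langle\xi_i,\pi(a)\xi_j\rangle)_{i,j}$ are nuclear, for all finite families of vectors $\xi_i$. The maps $a \mapsto c_t^*(1\otimes\pi(a))c_t$ in (E3) are then nuclear.

\begin{proposition} \label{prop nuclear}
Suppose that $\rho$ has no nonzero finite-dimensional subrepresentation. Then $R_w$ vanishes on every class that factors through a separable nuclear $C^*$-algebra. If $A$ is $K$-nuclear, then $R_w[v]=0$ for all $*$-homomorphisms $v\colon C^*(\Gamma)\to A$.
\end{proposition}
\begin{proof}
The representation $\rho\otimes\bar\rho$ has no invariant vectors. Haagerup's inequality \cite{Haagerup85} states that
\[
\Bigl\|\sum_s b_s\otimes c_s\Bigr\|^2\leq\Bigl\|\sum_s b_s\otimes\bar b_s\Bigr\|\,\Bigl\|\sum_s c_s\otimes\bar c_s\Bigr\|.
\]
Together with \eqref{eq gap}, it shows that for elements $b_s$ of any $C^*$-algebra,
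\begin{equation} \label{eq min}
\Bigl\|\av b_s\otimes\rho(s)\Bigr\|\leq\sqrt{1-\kappa}\,\max_s\|b_s\|.
\end{equation}

Let $B$ be nuclear, and let $\varphi_t$ and $\psi_t$ be equicontinuous representatives of $x\in E(C^*(\Gamma),B)$ and $y\in E(B,A)$. Let $C$ be the $C^*$-algebra generated by $\rho(\Gamma)$. Since $\widehat B$ is nuclear, $b\otimes c\mapsto\psi(b)c$ extends to a $*$-homomorphism from $\widehat B\otimes C$ to $\As C_0(\R,\NN)$. So for all $b_s\in\widehat B$,
\[
\limsup_{r\to\infty}\Bigl\|\av\psi_r(b_s)\rho(s)\Bigr\|\leq\sqrt{1-\kappa}\,\max_s\|b_s\|.
\]
By equicontinuity, this holds uniformly on compact sets of tuples $(b_s)$. We can therefore choose the function $r$ in (E1) so that, whenever $k\leq t$,
\[
\Bigl\|\av\psi_{r(t)}\bigl(\varphi_t(f_k\otimes s)\bigr)\rho(s)\Bigr\|\leq\sqrt{1-\kappa}\,\max_s\|\varphi_t(f_k\otimes s)\|+\frac1t.
\]
The resulting representative $\theta$ of $y\circ x$ satisfies
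\begin{equation} \label{eq small}
\|\Theta(f_k\otimes m)\|\leq\sqrt{1-\kappa}\qquad\text{for all $k$.}
\end{equation}
By the last claim in Proposition \ref{prop red}, we conclude that $R_w(y\circ x)=0$.

Now suppose $A$ is $K$-nuclear. By (E3), the class $\pm[v]$ has a representative $\theta$ such that $\theta(f_k\otimes s)$ is given by $\sigma_{k,t}(v_s)$, for nuclear ccp maps $\sigma_{k,t}\colon A\to\K\otimes M$. If $\beta\colon M_n(\C)\to\K\otimes M$ is ccp, then so is the map $b\otimes c\mapsto\beta(b)c$ on $M_n(\C)\otimes C$. Each $\sigma_{k,t}$ is a pointwise limit of ccp factorisations through matrix algebras. So \eqref{eq min} again implies \eqref{eq small}, and $R_w[v]=0$.
\end{proof}

\section{Almost central vectors}

Let $A$, $\tau$, $M$ and $u\colon\Gamma\to U(A)$ be as in Subsection \ref{sec main}. We apply Section \ref{sec red} with $\iota$ the GNS representation and $w=\iota\circ u$. By \eqref{eq mult},
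\begin{equation} \label{eq unit}
R_w[u]=[L^2(P)],\qquad\dim_1R_w[u]=1.
\end{equation}

A \emph{$(D,M)$-bimodule} will mean a Hilbert space with a representation of the $C^*$-algebra $D$, and a commuting normal unital right action of $M$. We use Stinespring's construction in the following form. Let $\beta$ be a ccp map from $D$ to the operators on a right Hilbert $M$-module that commute with $M$, and let $\xi$ be a unit vector in this module. Then there is a unit vector $\eta$ in a $(D,M)$-bimodule such that
\begin{equation} \label{eq Stinespring}
\langle d\,\eta\,x,\eta\rangle=\langle\beta(d)\xi x,\xi\rangle\qquad\text{for all $d\in D$ and $x\in M$.}
\end{equation}
Indeed, one extends $\beta$ unitally to the unitisation of $D$, and takes $\eta=1\otimes\xi$.

\subsection{An invariant of $C^*$-algebras}

\begin{definition}
For a separable $C^*$-algebra $B$, let
\[
\nu(B):=\sup\ \av\langle\alpha(u_s)\,\xi\,w_s^{-1},\xi\rangle\quad\in[0,1].
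\]
The supremum is over all ccp maps $\alpha\colon A\to B\otimes\K$, and all unit vectors $\xi$ in $(B\otimes\K,M)$-bimodules. The sum is real because $S$ is symmetric.
\end{definition}

\begin{lemma} \label{lem nu}
One has $\nu(B\otimes\K)=\nu(B)$ and $\nu(\Sigma B)\leq\nu(B)$. For countable direct sums, and for ideals $I\subset B$,
\[
\nu\Bigl(\bigoplus_iB_i\Bigr)\leq\sup_i\nu(B_i),\qquad\nu(B)\leq\max\bigl(\nu(I),\nu(B/I)\bigr).
\]
\end{lemma}
\begin{proof}
The first equality is clear. The quadratic form in the definition of $\nu$ is additive over orthogonal sums of bimodules, so we may estimate it on each summand. It is zero on bimodules with zero left action. This proves the claim about direct sums.

If $I\subset B$ is an ideal, a bimodule splits into the essential subspace of $I\otimes\K$ and its complement. On the complement, $B\otimes\K$ acts through $(B/I)\otimes\K$. On the essential subspace, $\alpha$ is the pointwise strong limit of the ccp maps $e_n\alpha(\cdot)e_n$, for an approximate unit $(e_n)$ of $I\otimes\K$.

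Finally, let $\alpha\colon A\to C_0(\R,B\otimes\K)$ be ccp, and let $\varepsilon>0$. Partition $\R$ into intervals $F_i$, with points $x_i\in F_i$, such that each $\alpha(u_s)$ varies by less than $\varepsilon$ on $F_i$. The spectral projections of $C_0(\R)$ for the sets $F_i$ split a nondegenerate bimodule into $(B\otimes\K,M)$-bimodules. On the $i$th of these, $\alpha(u_s)$ is within $\varepsilon$ of $\alpha(u_s)(x_i)$. So $\nu(\Sigma B)\leq\nu(B)+\varepsilon$.
\end{proof}

\subsection{Behaviour under $\KK$-equivalence}

\begin{proposition} \label{prop central}
If $A$ is built from $B$, then $\nu(B)=1$.
\end{proposition}
\begin{proof}
First suppose that $1_A=y\circ x$, with $x\in\KK(A,D)$ and $y\in\KK(D,A)$. By (E2), these classes are represented by ccp maps $\varphi_t$ and $\psi_t$. By (E1), the class $[u]$ has a representative $\theta$ that maps $f_k\otimes s$ to $\psi_{r(t)}\varphi_t(f_k\otimes u_s)$. By \eqref{eq unit} and Proposition \ref{prop red}, there is a $k$ with $1\in\spec\Theta(f_k\otimes m)$.

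So for every $\varepsilon>0$ there are $t\geq1$, $x_0\in\R$ and a unit vector $\xi\in H$ such that
\[
\av\langle\beta(\alpha(u_s))\,\xi\,w_s^{-1},\xi\rangle>1-\varepsilon,
\]
where $\alpha(a):=\varphi_t(f_k\otimes a)\in\widehat D$ and $\beta(d):=\psi_{r(t)}(d)(x_0)\in\K\otimes M$. Both maps are ccp. Applying \eqref{eq Stinespring} to $\beta$, we find that $\nu(\Sigma D)=1$. Hence $\nu(D)=1$.

Now let $\mathcal C$ be the class of separable algebras that are $\KK$-equivalent to some $D$ with $\nu(D)\leq\nu(B)$. By Lemma \ref{lem nu}, it is closed under suspension and countable direct sums. A morphism in $\KK(D_1,D_2)\cong\KK^1(\Sigma D_1,D_2)$ is represented by a semisplit extension
\[
0\to D_2\otimes\K\to D\to\Sigma D_1\to0,
\]
and $D$ is a cone of this morphism. By Lemma \ref{lem nu} again, $\mathcal C$ is closed under cones. So $A$ is $\KK$-equivalent to an algebra $D$ with $\nu(D)\leq\nu(B)$. We saw above that $\nu(D)=1$.
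\end{proof}

\begin{corollary} \label{cor countable}
Let $(A_i,\tau_i,u^i)$ be an uncountable family of triples as in Subsection \ref{sec main}, for one group $\Gamma$, with associated $M_i$ and $w^i$. Suppose all $A_i$ are built from one separable algebra $B$. Then there are two distinct indices such that, for both of their orderings $(i,j)$, some $(A_j,M_i)$-bimodule contains a vector $\zeta\neq0$ with
\[
u^j_g\,\zeta=\zeta\,w^i_g\qquad\text{for all $g\in\Gamma$.}
\]
\end{corollary}
\begin{proof}
By Proposition \ref{prop central}, for each $i$ there are $\alpha_i$ and $\xi_i$ for which the sum defining $\nu(B)$ exceeds $1-\kappa/2$. Since $B\otimes\K$ is separable, there are $i\neq j$ with $\|\alpha_i(u^i_s)-\alpha_j(u^j_s)\|<\kappa/2$ for all $s\in S$. This condition is symmetric in $i$ and $j$, and implies that
\[
\av\langle\alpha_j(u^j_s)\,\xi_i\,(w^i_s)^{-1},\xi_i\rangle>1-\kappa.
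\]
Apply \eqref{eq Stinespring} to $\alpha_j$ and $\xi_i$, and restrict to the subspace where $1\in A_j$ acts as the identity. There $\Gamma$ acts by $\zeta\mapsto u^j_g\zeta(w^i_g)^{-1}$, and $m$ has spectrum above $1-\kappa$. By \eqref{eq gap}, there is a nonzero invariant vector.
\end{proof}

\section{Proofs of the results}

\subsection{Rigidity and Dirac induction}

\begin{proof}[Proof of Theorem \ref{thm main}]
(a) Apply Section \ref{sec red} to the algebra $M_2(M)$, with its normalised trace $\tau_2$, the representation $w=u\oplus v$, and $\iota(a)=a\oplus0$. The matrix units $e_{11}$ and $e_{22}$ lie in $P=w(\Gamma)'\cap M_2(M)$.

For $u$, the space in \eqref{eq mult} is $e_{11}L^2(P)$. For $v$, left multiplication by $e_{21}$ identifies it with $e_{22}L^2(P)$, as a right $P$-module. If $[u]=[v]$, then for all central projections $z\in P$,
\[
\tau_2(ze_{11})=\dim_zR_w[u]=\dim_zR_w[v]=\tau_2(ze_{22}).
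\]
So $e_{11}$ and $e_{22}$ have the same centre-valued trace, and are equivalent in $P$. A partial isometry from $e_{11}$ to $e_{22}$ has the form $ye_{21}$, for a unitary $y\in M$. It lies in $P$ precisely if $v_gy=yu_g$ for all $g\in\Gamma$.

(b) Take $w=\iota\circ u$, with $\iota$ the GNS representation. Then $\rho$ is a multiple of the conjugate of the representation of $\Gamma$ on $L^2(M)$ by left multiplication. So Proposition \ref{prop nuclear} applies. By \eqref{eq unit}, the class $R_w[u]$ has infinite order. Hence no nonzero multiple of $[u]$ factors through a nuclear algebra, and $A$ is not $K$-nuclear. If $A$ were $E$-equivalent to a nuclear algebra, then $[u]=1_A\circ[u]$ would factor through that algebra.
\end{proof}

Corollary \ref{cor UCT} follows by taking $\tau$ to be the canonical trace, and $u$ the inclusion of the infinite Kazhdan subgroup $\Gamma$. The representation of $\Gamma$ on $L^2(M)=\ell^2(\Gamma')$ is a multiple of the regular representation, so $u$ is weakly mixing.

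\begin{proof}[Proof of Corollary \ref{cor Dirac}]
If all noncompact simple factors are of the stated types, then $G$ has the Haagerup property. The Dirac element is then invertible in $\KK^G$ \cite{HK}, so every $D_A$ is invertible.

Otherwise, $G$ has a closed noncompact simple factor with property (T) \cite{BHV}. This factor contains a lattice $\Gamma$ \cite{Borel}, which is infinite and has property (T). For $A=C_0(G/\Gamma)$, the algebra $A\rtimes_rG$ is Morita equivalent to $C^*_r(\Gamma)$. The source of $D_A$ is the crossed product of a proper action on a locally compact space, and is therefore nuclear. By Corollary \ref{cor UCT}, these two algebras are not $E$-equivalent.
\end{proof}

\subsection{Invariants of the $\KK$-class}

In this subsection, $A=C^*_r(\Gamma)$ and $M=L\Gamma$, and $u_g=w_g$ are the canonical unitaries. Every right Hilbert $M$-module is contained in a multiple of $\ell^2(\Gamma)$. On any such module, we write $\rho(g)\xi=\xi u_g^{-1}$.

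\begin{proof}[Proof of Theorem \ref{thm invariants}(a)]
Let $c>\Lcb(B)$. We will approximate the function $1$ on $\Gamma$ pointwise by elements of the Fourier algebra with Herz--Schur norm at most $c$. By definition, this shows that $\Lcb(\Gamma)\leq c$.

Let $\varepsilon>0$. By Proposition \ref{prop central}, there are $\alpha$ and $\xi$ such that the function
\[
\phi_0(g):=\langle\alpha(u_g)\rho(g)\xi,\xi\rangle
\]
has average greater than $1-\varepsilon$ over $S$. By \eqref{eq Stinespring}, it is the matrix coefficient of a vector $\eta$ of norm at most one in a unitary representation. By \eqref{eq gap},
\[
1-\varepsilon<\|\eta\|^2-\kappa\|\eta-p\eta\|^2.
\]
It follows that $|\phi_0(g)-1|\leq\varepsilon+2\varepsilon/\kappa$ for all $g\in\Gamma$.

The identity map of $B\otimes\K$ is a pointwise limit of finite rank maps $T$ with $\|T\|_{\mathrm{cb}}\leq c$. So $\phi_0$ is a pointwise limit of the functions
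\[
\phi_T(g):=\langle T\alpha(u_g)\rho(g)\xi,\xi\rangle.
\]
Write $T\alpha(a)=\sum_i\omega_i(a)b_i$, a finite sum with $\omega_i\in A^*$. Then
\[
\phi_T(g)=\sum_i\omega_i(u_g)\langle\rho(g)\xi,b_i^*\xi\rangle.
\]
In each term, the first factor lies in the Fourier--Stieltjes algebra and the second in the Fourier algebra. So $\phi_T$ lies in the Fourier algebra. By the factorisation theorem for completely bounded maps, $T\alpha(a)$ acts as $W_1^*\pi(a)W_2$, for a representation $\pi$ of $A$ and operators with $\|W_1\|\,\|W_2\|\leq c$. Since $T\alpha(a)$ commutes with $\rho(\Gamma)$,
\[
\phi_T(h^{-1}g)=\bigl\langle\pi(u_g)W_2\rho(g)\xi,\ \pi(u_h)W_1\rho(h)\xi\bigr\rangle.
\]
Hence $\phi_T$ has Herz--Schur norm at most $c$.
\end{proof}

For a finite family $x=(x_i)$ in a tracial von Neumann algebra, let $[x]$ be the norm of the operator $\zeta\mapsto\sum_ix_i\zeta x_i^*$ on its $L^2$-space. Pisier \cite{Pisier} proved that $[x]^{1/2}$ is the norm of $x$ in the complex interpolation space halfway between the row norm and the column norm. So for a completely bounded map $\beta$ between two such algebras,
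\begin{equation} \label{eq Pisier}
[(\beta(x_i))]\leq\|\beta\|_{\mathrm{cb}}^2\,[(x_i)].
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm invariants}(b)]
Choose $\varepsilon\in(0,1)$ with $(1-\varepsilon)^2>1-\kappa$. By Proposition \ref{prop central}, there are $\alpha$ and $\xi$ such that, with $b_s:=\alpha(u_s)$,
\[
\langle X\xi,\xi\rangle>1-\varepsilon,\qquad X:=\av b_s\rho(s)=X^*.
\]
After small perturbations, we may assume that $\alpha$ maps into $B_n:=M_n(C^*_r(\Gamma'))$ for some $n$, and that $x\mapsto\xi x$ extends to a bounded operator $L_\xi$ on $L^2(M)$. Then $\beta(b):=L_\xi^*bL_\xi$ is a completely positive map $B_n\to M$.

Let $N_n:=M_n(L\Gamma')$. Since $\Gamma'$ is weakly amenable, finitely supported multipliers give maps $T_i\colon N_n\to B_n$, with uniformly bounded cb-norms, that converge pointwise to the identity on $B_n$. Applying \eqref{eq Pisier} to the maps $\beta\circ T_i$, we find a constant $c$ such that $[(\beta(x_l))]\leq c\,[(x_l)]$ for all finite families in $B_n$.

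Let $Y$ be the operator $\zeta\mapsto\av b_s\zeta b_s^*$ on $L^2(N_n)$. For $\sigma\in S^k$, let $b_\sigma$ and $u_\sigma$ be the corresponding products of the $b_s$ and the $u_s$. For even $k$,
\[
\begin{split}
(1-\varepsilon)^{2k}\leq\langle X^k\xi,\xi\rangle^2
&=\Bigl||S|^{-k}\sum_\sigma\tau(\beta(b_\sigma)u_\sigma^*)\Bigr|^2
\leq|S|^{-k}\sum_\sigma\|\beta(b_\sigma)\|_2^2\\
&\leq|S|^{-k}[(\beta(b_\sigma))]\leq c\,|S|^{-k}[(b_\sigma)]=c\,\|Y^k\|.
\end{split}
\]
Letting $k\to\infty$ gives $\|Y\|\geq(1-\varepsilon)^2>1-\kappa$.

Let $N_\infty:=\B(\ell^2)\bar\otimes N_n$. By Kasparov's Stinespring theorem, $\alpha=W^*\pi(\cdot)W$, for a $*$-homomorphism $\pi\colon A\to N_\infty$ and a contractive column $W$ over $N_n$. Let $\Gamma$ act on $\pi(1)L^2(N_\infty)\pi(1)$ by conjugation. The operator $Y$ is the compression of $m$ by the contraction $\zeta\mapsto\pi(1)W\zeta W^*\pi(1)$. By \eqref{eq gap}, there is an invariant vector $\zeta\neq0$.

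A nonzero spectral projection $q$ of $|\zeta|$, for a set bounded away from zero, has finite trace and commutes with $\pi(A)$. So we obtain a unital $*$-homomorphism $A\to qN_\infty q$. As $\Gamma$ has no nontrivial amenable normal subgroups, $A$ has a unique tracial state \cite{BKKO}. Hence this homomorphism preserves normalised traces, and extends to an embedding of $L\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm invariants}(c)]
Suppose there are uncountably many such groups. Every countable Kazhdan group is a quotient of a finitely presented one \cite{Shalom}. So there are a single Kazhdan group $\Gamma$ and uncountably many distinct normal subgroups $N_i<\Gamma$, such that each $\Gamma_i=\Gamma/N_i$ has no nontrivial finite normal subgroups, and $A_i=C^*_r(\Gamma_i)$ is built from $B$.

Let $i\neq j$ and $\zeta$ be as in Corollary \ref{cor countable}. For $g\in N_j$, we have $\zeta=\zeta w^i_g$. A nonzero vector in a multiple of $\ell^2(\Gamma_i)$ has a finite stabiliser. So the image of $N_j$ in $\Gamma_i$ is a finite normal subgroup, and $N_j\subset N_i$. By symmetry $N_i=N_j$, a contradiction.
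\end{proof}

\subsection{Orbits}

\begin{proof}[Proof of Proposition \ref{prop QR}]
Subgroups of finite index in $\Gamma$ are dense in $K$, because $K$ is connected. As $K$ has trivial centre, all nontrivial conjugacy classes of $\Gamma$ are infinite.

Let $u$ be the canonical homomorphism from $\Gamma$ to the unitary group of $A=C^*_r(\Gamma)$. Apply Section \ref{sec red} to $M=\End(V_\lambda)\otimes L\Gamma$ and $w_g=V_\lambda(g)\otimes u_g$, with $\iota$ the embedding of $A$ by a projection of rank one. Let $V$ be a finite-dimensional unitary representation of $K$. For $v=V\otimes u$, the space in \eqref{eq mult} consists of the square-summable families $(\xi_h)_{h\in\Gamma}$ in $\Hom(V_\lambda,V)$ such that
\[
V(g)\,\xi_h\,V_\lambda(g)^{-1}=\xi_{ghg^{-1}}\qquad\text{for all $g,h\in\Gamma$.}
\]
The norm of $\xi_h$ is constant on conjugacy classes, so $\xi_h=0$ for $h\neq e$. Therefore this space is $\Hom_\Gamma(V_\lambda,V)=\Hom_K(V_\lambda,V)$. The case $V=V_\lambda$ of this computation shows that $P=\C$, so $K_0(\J)=\Z$.

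Define $R^\lambda(x):=R_w(x\circ[u])$. By Proposition \ref{prop nuclear}, this map vanishes on classes that factor through nuclear algebras. We have just seen that $R^\lambda(j[V])$ is the multiplicity of $V_\lambda$ in $V$. By the theorem of Meinrenken and Sjamaar \cite{MS}, the multiplicity of $V_\lambda$ in $Q_K(N)$ is $Q(N_\lambda)$. The last claim follows because the orbit through $\lambda$ has quantisation $V_\lambda$, by the Borel--Weil--Bott theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop Planck}]
Equip $A_\chi$ with its canonical trace, and let $u^\chi\colon\Gamma\to U(A_\chi)$ be the canonical homomorphism. For $g\in Z$, we have $u^\chi_g=\chi(g)$. If uncountably many $A_\chi$ were built from $B$, Corollary \ref{cor countable} would give characters $\chi\neq\chi'$ and a vector $\zeta\neq0$ with $\chi'(g)\zeta=\chi(g)\zeta$ for all $g\in Z$. This is impossible.

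The infinite abelian group $Z$ has uncountably many characters, so no separable $B$ generates $\KK$. Localising subcategories are closed under retracts, so a countable set of objects generates the same one as its direct sum.
\end{proof}

\end{document}
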